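\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hmargin=1in,vmargin=1in]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\LA}{\langle}
\newcommand{\RA}{\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\Cone}{{\mathcal C}}
\newcommand{\eps}{\epsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Stable instanton--anti-instanton singularities]{Stable instanton--anti-instanton singularities in the Yang-Mills flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

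\begin{abstract}
We show that instantons and anti-instantons need not annihilate under the Yang-Mills flow, even for generic initial data. On the trivial $SU(2)$-bundle over the square flat four-torus, or over $S^2\times S^2$, an open set of connections bubbles off one of each at infinite time, at scale $t^{-1/2}$. This disproves the expectation that a generic solution eventually has small self-dual energy. The result follows from a general stability criterion, expressed in terms of harmonic two-forms. On a manifold with $b_1\le 1$, such mixed attractors over the product connection exist for some metric exactly when the intersection form is indefinite.
\end{abstract}

\maketitle

\thispagestyle{empty}

\section*{Introduction.}

Consider an $SU(N)$-bundle $E$ over a closed, connected, oriented Riemannian four-manifold $M$. A path of connections on $E$ solves the \emph{Yang-Mills flow} if
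$$\frac{\partial A}{\partial t}=-D_A^*F_A,$$
which is the equation of steepest descent for $\frac12\int_M|F_A|^2\,dV$. The curvature splits into self-dual and anti-self-dual parts $F^\pm$. We call $A$ an \emph{instanton} if $F^+=0$ and an \emph{anti-instanton} if $F^-=0$.

The analysis of the flow in this dimension began with Struwe \cite{struwe}. Waldron showed that instantons cannot bubble off in finite time \cite{waldron}, and later that every solution is smooth for all time \cite{lte}. What remains is the behavior as $t\to\infty$. This is studied in \cite{waldron} when $\|F^+\|_{L^2}$ is small. At the start of \S 3 of that paper it is suggested that, for $SU(2)$, a generic solution ends up in this regime: instantons and anti-instantons should cancel until only one kind is left. The suggestion rests on work of Bourguignon and Lawson \cite{bl}, who proved that a weakly stable $SU(2)$ Yang-Mills connection over a compact orientable homogeneous four-manifold is self-dual, anti-self-dual, or abelian.

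Later results on $S^4$ agree with this picture. Dayaprema and Waldron \cite{dw} proved convergence to an instanton whenever the energy in excess of the minimum is less than that of an instanton--anti-instanton pair. Tribe \cite{tribe} proved that $SO(4)$-equivariant solutions on the trivial bundle always become flat, and asked whether a compact example can bubble when a smooth minimizer is available. Bubbling at infinite time is known for equivariant data on the ball \cite{sstz}, for solutions constructed by gluing on $\R^4$ \cite{swz}, and for unstable holomorphic bundles over K\"ahler surfaces \cite{daskwent}. We are not aware of a published example in which bubbles of both kinds form for an open set of data.

This paper shows that the expected generic behavior fails, and that it fails on homogeneous manifolds. On the trivial $SU(2)$-bundle over $\R^4/\Z^4$ or $S^2\times S^2$ we find an $H^1$-open set of initial connections for which
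$$\|F^+(t)\|_{L^2}^2=\|F^-(t)\|_{L^2}^2>8\pi^2\quad\text{for all }t,$$
and for which an instanton and an anti-instanton bubble off as $t\to\infty$ (Theorem \ref{homogeneous}). The same holds for all nearby metrics. It also holds for $SU(3)$ on the torus, which is the setting of the gradient flow in lattice gauge theory \cite{luscher}. No stable non-minimal critical point is involved, since the Uhlenbeck limit is flat. If $b_1(M)\le1$, then any $k\le b^+$ instantons and $l\le b^-$ anti-instantons form stably for an open set of metrics, while no such mixture is stable when $M$ is definite (Theorem \ref{topological}). These results follow from a general criterion (Theorem \ref{main}), which also gives convergence and the exact rate, and which is sharp except in a borderline case (Proposition \ref{converse}). We do not decide whether generic solutions on the round $S^4$ converge to instantons.

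The mechanism is as follows. To leading order, the excess energy of a collection of small bubbles is a quadratic form $W$ in their squared scales. One part of $W$ is the dipole interaction between opposite charges \cite{cdg, taubespath, taubesmorse}, which attracts for suitable relative orientations; its effect on the flow over $S^4$ was computed formally by Friedan \cite{friedan}. The other part is the square of the gluing obstruction of Taubes and Donaldson \cite{taubesindef, donaldson}, which comes from harmonic two-forms and is nonnegative. When the second part dominates, each bubble lowers the energy by shrinking, and we obtain an attracting critical point at infinity in the sense of Bahri \cite{bahri}. The main analytic step is a \L ojasiewicz inequality at such a point (Proposition \ref{inequalities}). Inequalities of this kind near a single bubble were proved for the $H$-functional and for harmonic maps in \cite{mrs, rupflin}. Balancing conditions for bubbling sequences of Yang-Mills connections appear in \cite{wy, gauvrit}. Our proof cuts the bubbles out and takes a linear limit of what is left.

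\subsection*{Note on constants} We write $X\lesssim Y$ for $X\le CY$, and $X\asymp Y$ when also $Y\lesssim X$. Unless stated otherwise, the constants $C,c>0$ depend only on $M$ and on the configuration fixed in \S\ref{configs}. The $L^q(M)$ norm is $\|\cdot\|_q$, and $\|\cdot\|=\|\cdot\|_2$. Connections are smooth, and $[p]$ is the Dirac mass at $p$.

\section{Preliminaries}

\subsection{Basic identities} We use the norm $|\xi|^2=-\Tr\xi^2$ on $\su(N)$. Then
$$\Tr F\wedge F=(|F^-|^2-|F^+|^2)\,dV,\qquad \int_M\Tr F\wedge F=8\pi^2\kappa(E),$$
where $\kappa=c_2$. By the \emph{energy} of a set we mean the integral of $|F|^2$ over it. The stress-energy tensor of $F$ is the trace-free symmetric tensor with
$$S(X,X)=|\iota_XF|^2-\tfrac12|F|^2|X|^2=2\LA\iota_XF^+,\iota_XF^-\RA.$$
The Bianchi identity gives $(\operatorname{div}S)(X)=-\LA D^*F,\iota_XF\RA$. Hence, for a smooth function $h$,
\begin{equation}\label{pohozaev}
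P(h):=\int\LA S,\nabla^2h\RA=\int\LA D^*F,\iota_{\nabla h}F\RA,
\end{equation}
and along the flow
\begin{equation}\label{virial}
\frac{d}{dt}\int h|F|^2=-2\int h|D^*F|^2+2P(h).
\end{equation}

We also have $D^*F^\pm=\frac12D^*F$, and the Weitzenb\"ock formula on $\Lambda^\pm$ involves $F^\pm$ but not $F^\mp$ (see \cite{waldron}, \S 1.5). If $\zeta$ is a cutoff function and $\|F^\pm\|_{L^2(\supp\zeta)}$ is small, the Kato and Sobolev inequalities therefore give
\begin{equation}\label{weitz}
\|\nabla_A(\zeta F^\pm)\|+\|\zeta F^\pm\|_4\le C_\zeta\left(\|D^*F\|+\|F^\pm\|_{L^2(\supp\zeta)}\right).
\end{equation}

\subsection{Compactness and gauge fixing} We need Uhlenbeck's theorems \cite{uhllp, uhlrem} in the following standard form, and with the opposite orientation.

\begin{lemma}\label{compactness}
Let $A_j$ be connections of bounded energy over domains exhausting a four-manifold $U$, with smoothly convergent metrics, and suppose $\|F^+_{A_j}\|_{L^2}\to0$. After passing to a subsequence there are a finite set $Z$, an instanton $A_\infty$ over $U$, and smooth gauges in which $A_j\to A_\infty$ in $H^1_{loc}(U\setminus Z)$. The measures $|F_{A_j}|^2dV$ converge to $|F_{A_\infty}|^2dV+\sum_{z\in Z}m_z[z]$, where each $m_z$ is a positive integer multiple of $8\pi^2$.
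\end{lemma}

Here the convergence in local Coulomb gauges is strong because $d^++d^*$ is elliptic. The transition functions between Coulomb gauges converge in $H^2\cap C^0$ (\cite{taubespath}; see also \cite{sil}), so the gauges can be patched as in \cite{dk}, \S 4.4.2. Integrality of $m_z$ follows from the Chern-Weil formula on a small ball.

From now on $\Gamma$ is a flat $SU(N)$-connection over $M$, and $d$ denotes its covariant differential.

\begin{lemma}\label{slice}
If $\|B-\Gamma\|_{H^1}$ is small, there is a smooth gauge transformation $u$ such that $v=u(B)-\Gamma$ satisfies $d^*v=0$ and $\|v\|_{H^1}\lesssim\|B-\Gamma\|_{H^1}$.
\end{lemma}

\begin{proof}
Apply the continuity method of \cite{uhllp} to $\Gamma+w$, where $w=s(B-\Gamma)$ and $0\le s\le1$, among solutions with $\|v\|_{H^1}$ small. Openness holds because $d^*D_{\Gamma+v}$ is invertible on $(\ker d)^\perp$ when $\|v\|_4$ is small. For the a priori bound, write $du=uw-vu$, and let $\bar u$ be the projection of $u$ onto $\ker d$. Since $d^*v=0$,
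$$\|du\|^2\lesssim\|w\|\,\|du\|+\|u-\bar u\|_4\|v\|_4\|du\|.$$
Thus $\|du\|+\|v\|\lesssim\|w\|$, and the $H^1$ bound follows from $\|v\|_{H^1}\lesssim\|F_{\Gamma+w}\|+\|v\|+\|v\|_{H^1}^2$. The corresponding $W^{1,3}$ estimate gives closedness and regularity, as in \cite{uhllp}.
\end{proof}

\subsection{The unit instanton} For $\sigma=\pm$, the BPST connection on $\R^4$ with $F^\sigma=0$ is given in singular gauge by
\begin{equation}\label{bpst}
\theta^\sigma=\frac{\iota_x\mu^\sigma}{\pi^2|x|^2(1+|x|^2)}.
\end{equation}
The constant form $\mu^\sigma\in\Lambda^\sigma\otimes\su(N)$, viewed as a map $\Lambda^\sigma\to\su(N)$, is a nonzero multiple of an isometry onto the standard $\su(2)$. The energy density is $48(1+|x|^2)^{-4}$. The total energy is $8\pi^2$, and half of it lies in the unit ball. Up to translation, dilation and gauge, $\theta^\sigma$ is the only $SU(N)$-connection with $F^\sigma=0$ and energy $8\pi^2$ \cite{ahs}. The closed cone
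$$\Cone^\sigma=\{s\Ad(g)\mu^\sigma: s\ge0,\ g\in SU(N)\}$$
is $SO(4)$-invariant, so it is defined at each point of $M$.

\subsection{Configurations}\label{configs} A \emph{configuration} consists of a flat connection $\Gamma$, distinct points $p_1,\dots,p_n\in M$ with $n\ge1$, and signs $\sigma_1,\dots,\sigma_n$. We require that
\begin{equation}\label{regular}
b\wedge b=0\quad\text{for every $\Gamma$-harmonic one-form $b$ with values in the adjoint bundle,}
\end{equation}
so that $\Gamma+b$ is flat. This holds for the product connection if $b_1(M)\le1$. The sign $\sigma_i=+$ will mark an instanton and $\sigma_i=-$ an anti-instanton, so that $F^{\sigma_i}$ is the \emph{small} half of the curvature near $p_i$. Let $E$ be the bundle with $\kappa(E)=\sum\sigma_i$, and write $p=\{p_1,\dots,p_n\}$.

Fix $\rho>0$ such that the balls $B_{4\rho}(p_i)$ are convex and disjoint, and put $B_i=B_\rho(p_i)$ and $\Omega=M\setminus\bigcup B_i$. For small $\eps$, let $\U_\eps$ be the set of connections $A$ on $E$ such that
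\begin{enumerate}
\item[(U1)] the energy outside $\bigcup B_\eps(p_i)$ is less than $\eps$;
\item[(U2)] $\|F^{\sigma_i}\|^2_{L^2(B_i)}<\eps$ and $\big|\|F\|^2_{L^2(B_i)}-8\pi^2\big|<\eps$ for each $i$;
\item[(U3)] $\|u(A)-\Gamma\|_{L^2(\Omega)}<\eps$ for some bundle isomorphism $u$ over $\Omega$.
\end{enumerate}
This set is gauge-invariant and $H^1$-open. It is nonempty, as one sees by grafting small cut-off copies of $\theta^{\sigma_i}$ into $\Gamma$.

For $A\in\U_\eps$, let $B_{\lambda_i}(x_i)$ be a smallest ball of energy $4\pi^2$ with center in $\bar B_{\rho/2}(p_i)$. Then $\lambda_i\le\eps$ and $\dist(x_i,p_i)\le2\eps$. Fix a smooth function $\psi:M\to[-1,1]$ equal to $\sigma_i$ on $B_{3\rho}(p_i)$, and for a two-form $\omega$ put
$$\omega^\flat=(1+\psi)\omega^++(1-\psi)\omega^-,\qquad|\omega|_\psi^2=\LA\omega,\omega^\flat\RA.$$
Near $p_i$ we have $\omega^\flat=2\omega^{\sigma_i}$. We associate to $A$ the function $r=\dist(\cdot,\{x_1,\dots,x_n\})$ and the numbers
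$$e=\|F\|^2-8\pi^2n,\qquad\tau=\|D^*F\|,\qquad\lambda=\max_i\lambda_i,\qquad\delta=\lambda^2+\Big(\int|F|_\psi^2\Big)^{1/2}.$$

Finally, fix cutoffs $\zeta_i$ equal to one on $B_i$ and supported in $B_{2\rho}(p_i)$. For $y_i\in\bar B_{\rho/2}(p_i)$ define
$$h_y=\tfrac12\sum\zeta_i\dist(\cdot,y_i)^2.$$
Since $S$ is trace-free, on $B_{2\rho}(p_i)$ we have
\begin{equation}\label{tracefree}
|\LA S,\nabla^2h_y\RA|\lesssim\dist(\cdot,y_i)^2\,|F^+||F^-|.
\end{equation}

\subsection{The interaction form}\label{interaction} On two-forms with values in the adjoint bundle of $\Gamma$, let $\Pi$ be the harmonic projection, $G$ the Green operator of the Hodge Laplacian, and
$$T=(dd^*-d^*d)G.$$
The operator $\Pi$ preserves $\Lambda^\pm$ and has a smooth kernel. The operator $T$ exchanges $\Lambda^+$ and $\Lambda^-$, and its kernel is smooth off the diagonal. Let $\Cone=\prod_i\Cone^{\sigma_i}_{p_i}$, and for $\mu=(\mu_i)\in\Cone$ define
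\begin{equation}\label{W}
W(\mu)=2\sum_{\sigma_i=\sigma_j}\LA\mu_i,\Pi(p_i,p_j)\mu_j\RA-2\sum_{\sigma_i\ne\sigma_j}\LA\mu_i,T(p_i,p_j)\mu_j\RA,
\end{equation}
where the sums are over ordered pairs $(i,j)$.

\begin{defn}
The configuration is \emph{positive} if $W(\mu)>0$ for all nonzero $\mu\in\Cone$.
\end{defn}

Put $J=\sum\mu_i[p_i]$, $\alpha_\mu=2d^*GJ$, and $\Phi=(T-\Pi)J$. As distributions, $d\alpha_\mu=J+\Phi$. Away from $p$, the form $\Phi$ is closed and coclosed. Near $p_i$ the component $\Phi^{\sigma_i}$ is smooth, so that
\begin{equation}\label{Wphi}
(d\alpha_\mu)^\flat=2J+\Phi^\flat\ \text{ with $\Phi^\flat$ smooth},\qquad W(\mu)=-2\sum\LA\mu_i,\Phi^{\sigma_i}(p_i)\RA.
\end{equation}
In normal coordinates at $p_i$, the leading term of $\alpha_\mu$ is $\iota_x\mu_i/(\pi^2|x|^4)$. Differentiating, with $\nu=x/|x|$, we find
\begin{equation}\label{pole}
\iota_\nu\Phi^{-\sigma_i}=-\frac{2}{\pi^2|x|^4}\,\iota_\nu\mu_i+O(|x|^{-3}).
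\end{equation}

For a one-form $\alpha$ on $M\setminus p$, define
$$Q(\alpha)=\int_{M\setminus p}|d\alpha|_\psi^2-\int d\psi\wedge\Tr(\alpha\wedge d\alpha).$$

\begin{lemma}\label{identities}
For $\mu\in\Cone$ and $\beta\in H^1(M)$,
$$Q(\alpha_\mu+\beta)=W(\mu)+\|d\beta\|^2,\qquad\int_{M\setminus p}\LA S_\Phi,\nabla^2h_p\RA=-2W(\mu),$$
where $S_\Phi$ is the stress-energy tensor of $\Phi$.
\end{lemma}

\begin{proof}
Since $|\omega|^2_\psi\,dV=|\omega|^2dV-\psi\Tr\omega\wedge\omega$, Stokes's theorem gives $Q(\beta)=\|d\beta\|^2$. If $\beta$ vanishes near $p$, the same computation shows that the cross term in $Q(\alpha_\mu+\beta)$ is $2\int\LA\Phi,d\beta\RA=0$. Such forms are dense in $H^1$, and the cross term is $H^1$-continuous because $\Phi^\flat$ is bounded. So it always vanishes.

To find $Q(\alpha_\mu)$, approximate $J$ by smooth forms $J_s$ which are supported in $\bigcup B_s(p_i)$, have type $\sigma_i$ near $p_i$, and are bounded in $L^1$. Let $\alpha_s$ and $\Phi_s$ be the corresponding forms. As $d\alpha_s=J_s+\Phi_s$ is twice the orthogonal projection of $J_s$ onto the exact forms,
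$$Q(\alpha_s)=\|d\alpha_s\|^2=2\|J_s\|^2+2\LA J_s,\Phi_s\RA.$$
Expanding the definition instead gives
$$Q(\alpha_s)=2\|J_s\|^2+4\LA J_s,\Phi_s\RA+\int|\Phi_s|_\psi^2-\int d\psi\wedge\Tr(\alpha_s\wedge d\alpha_s).$$
The last two terms together tend to $Q(\alpha_\mu)$, and $-2\LA J_s,\Phi_s\RA\to W(\mu)$. This proves the first identity.

The second integral converges by (\ref{tracefree}), and $S_\Phi$ is divergence-free away from $p$. By (\ref{pole}), the integral equals
$$-\lim_{s\to0}\sum_i s\int_{\partial B_s(p_i)}2\LA\iota_\nu\Phi^{\sigma_i},\iota_\nu\Phi^{-\sigma_i}\RA=4\sum_i\LA\Phi^{\sigma_i}(p_i),\mu_i\RA.$$
Here we used $\operatorname{Vol}(S^3)=2\pi^2$, and $\LA\iota_\nu\omega,\iota_\nu\omega'\RA=\frac12\LA\omega,\omega'\RA$ for forms of the same type. Now apply (\ref{Wphi}).
\end{proof}

\section{Estimates near a configuration}

\subsection{Linear estimates}

\begin{lemma}\label{linear}
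For $1<q<\infty$ and any one-form $v$,
\begin{equation}\label{Lq}
\|v\|_{W^{1,q}}\le C_q\left(\|(dv)^\flat\|_q+\|d^*v\|_q+\|v\|_1\right).
\end{equation}
If $v$ is coclosed and orthogonal to the harmonic forms, the last term may be omitted, and $\|v\|_{5/4}\lesssim\|(dv)^\flat\|_1$. A set of such forms with $\|(dv)^\flat\|_1$ bounded is precompact in $L^{5/4}$.
\end{lemma}

\begin{proof}
The operator $v\mapsto((dv)^\flat,d^*v)$ has injective symbol, since at each point one of $1\pm\psi$ is at least one. It therefore has a left parametrix of order $-1$. This gives (\ref{Lq}), and the parametrix maps $L^1$ compactly into $L^{5/4}$. It remains to identify the kernel. If $(dv)^\flat=0$, then $dv=0$ wherever $|\psi|<1$, while $d\psi=0$ wherever $|\psi|=1$. So $\|dv\|^2=Q(v)=0$, and the kernel consists of the harmonic forms.
\end{proof}

\subsection{Removing the bubbles}

\begin{lemma}\label{profile}
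Suppose that $A_j\in\U_\eps$ satisfy $\lambda_i\to0$, $\|F^{\sigma_i}\|_{L^2(B_i)}\to0$ and $\|F\|^2_{L^2(B_i)}\to8\pi^2$. After rescaling by $\lambda_i$ in normal coordinates at $x_i$, the $A_j$ converge modulo gauge in $H^1_{loc}(\R^4)$ to the BPST connection $\theta^{\sigma_i}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{compactness} to any subsequence. Rescaled balls of radius less than one have energy less than $4\pi^2$, so $Z$ is empty. The limit has energy between $4\pi^2$ and $8\pi^2$, hence exactly $8\pi^2$. The choice of $x_i$ and $\lambda_i$ forces its center to be the origin and its scale to be one.
\end{proof}

In the next statement and its proof, the index $j$ is mostly suppressed. Positivity of the configuration is not assumed.

\begin{prop}\label{limit}
Let $A_j\in\U_{\eps_j}$ with $\eps_j\to0$. Along a subsequence, the following hold.

\noindent\emph{(a)} $\|r^2F\|_{20/11}+\|r^3F\|\lesssim\delta$ and $\|rF\|\lesssim\delta+\lambda$.

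\noindent\emph{(b)} Outside balls about the $x_i$ whose radii tend to zero, there are gauges in which $A_j=\Gamma+b+a$, where $b$ is harmonic and tends to zero, and $d^*a=0$. There are $\mu\in\Cone$ and $\beta\in H^1(M)$ such that, with $\alpha=\alpha_\mu+\beta$,
$$a/\delta\rightharpoonup\alpha\ \text{ in }H^1_{loc}(M\setminus p),\qquad F/\delta\rightharpoonup d\alpha\ \text{ in }L^2_{loc}(M\setminus p).$$
Moreover $|\mu_i|=|\mu^{\sigma_i}|\lim\lambda_i^2/\delta$.

\noindent\emph{(c)} The limit
$$\Theta=\lim\delta^{-2}\int|F|_\psi^2-\int_{M\setminus p}|d\alpha|_\psi^2$$
exists and is nonnegative, and
$$e/\delta^2\to W(\mu)+\|d\beta\|^2+\Theta.$$
The quantities $\mu$, $d\beta$ and $\Theta$ do not all vanish.
\end{prop}

\begin{proof}
\emph{Step 1: cutting off.} By Lemma \ref{profile}, we may choose $R=R_j\to\infty$ so slowly that $R^{11}\lambda\to0$ and the following two conditions hold for each $i$. The rescaled curvature is within $R^{-2}$ of the BPST curvature in $L^2(B_{2R})$. On the annulus $R\le|x|\le2R$, in a suitable gauge, the rescaled connection form $\theta$ satisfies $\|\theta-\theta^{\sigma_i}\|_{H^1}\le R^{-10}$.

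Call $B_{2R\lambda_i}(x_i)$ the $i$th \emph{core}. Let $\chi=\chi(|x|/R)$ be a cutoff which vanishes for $|x|\le R$ and equals one near $|x|=2R$. On each core, replace $A$ by the connection $\chi\theta$ on the trivial bundle. This gives a smooth connection $\tilde A$ over $M$, whose curvature $\tilde F$ tends to zero in $L^2$.

Let $f_i$ be the restriction of $\tilde F^{\sigma_i}$ to the $i$th core. In the Euclidean model, with $\sigma=\sigma_i$,
$$F_{\chi\theta^\sigma}^\sigma=(d\chi\wedge\theta^\sigma)^\sigma+(\chi^2-\chi)(\theta^\sigma\wedge\theta^\sigma)^\sigma,$$
and $(d|x|\wedge\iota_\nu\mu^\sigma)^\sigma=\frac12\mu^\sigma$. By (\ref{bpst}), this form has $L^2$ norm $O(R^{-2})$ and integral $\mu^\sigma+O(R^{-2})$. Consequently, in the trivialization of the core,
\begin{equation}\label{source}
\|f_i\|\lesssim R^{-2},\qquad\lambda_i^{-2}\int f_i\,dV\to\mu^{\sigma_i}.
\end{equation}
Outside the cores, $\|\tilde F^\flat\|_{L^2}\lesssim\delta$. H\"older's inequality on the cores then gives, for $m\ge0$ and $1\le q\le2$,
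\begin{equation}\label{weightedsource}
\|r^m\tilde F^\flat\|_q\lesssim\delta+R^{-2}(R\lambda)^{m-2+4/q}.
\end{equation}

\emph{Step 2: gauge fixing.} By Lemma \ref{compactness}, $\tilde A$ converges modulo gauge in $H^1(M)$ to a flat connection. Over $\Omega$, the transformations relating this gauge to the one in (U3) are bounded in $H^1$, and a weak limit identifies the flat connection with $\Gamma$. The identification extends over $M$, since $\pi_1(\Omega)=\pi_1(M)$. By Lemma \ref{slice} we may write $\tilde A=\Gamma+b+a$, where $b$ is harmonic, $a$ is coclosed and orthogonal to the harmonic forms, and both tend to zero in $H^1$. By (\ref{regular}),
\begin{equation}\label{equation}
da=\tilde F-a\wedge a-[b\wedge a],\qquad\|a\|_4+\|b\|_\infty\to0.
\end{equation}

\emph{Step 3: estimates.} Apply Lemma \ref{linear} with $q=4/3$, using $W^{1,4/3}\subset L^2$ and (\ref{weightedsource}). The last two terms of (\ref{equation}) can be absorbed, and we obtain $\|a\|\lesssim\delta+\lambda/R$. Since $\lambda^2\le\delta$, it follows that
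\begin{equation}\label{quadratic}
\|a\wedge a\|_1=o(\delta).
\end{equation}
We have $\|\tilde F^\flat\|_1\lesssim\delta$, so the $L^1$ statement of Lemma \ref{linear} gives
$$\|(da)^\flat\|_1+\|a\|_{5/4}\lesssim\delta.$$

Next apply (\ref{Lq}) to $r^ma$, where $m\ge1$. With $1/q^*=1/q-1/4$ we have $\|r^ma\wedge a\|_q\lesssim\|a\|_4\|r^ma\|_{q^*}$, so this term is again absorbed, and
$$\|r^ma\|_{W^{1,q}}+\|r^ma\|_{q^*}+\|r^m\tilde F\|_q\lesssim\|r^m\tilde F^\flat\|_q+\|r^{m-1}a\|_q.$$
Take in turn
$$(m,q)=(1,\tfrac54),\quad(2,\tfrac{20}{11}),\quad(3,2),$$
for which $q^*=\frac{20}{11},\frac{10}3,4$. In each case the right-hand side is $O(\delta)$, by (\ref{weightedsource}) and the preceding case. For $(m,q)=(1,2)$ it is $O(\delta+\lambda)$. On the cores,
$$\|r^2F\|_{L^{20/11}}+\|r^3F\|_{L^2}\lesssim(R\lambda)^{11/5}\lesssim\lambda^2,\qquad\|rF\|_{L^2}\lesssim\lambda,$$
the last bound by comparison with the BPST curvature. This proves (a).

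\emph{Step 4: the limit.} By Step 3, a subsequence of $a/\delta$ converges to a coclosed form $\alpha$, strongly in $L^{5/4}(M)$ and weakly in $H^1_{loc}(M\setminus p)$. Then $F/\delta\rightharpoonup d\alpha$ by (\ref{equation}).

On the $i$th core, let $g$ be the change of frame from the trivialization of Step 1 to a $\Gamma$-parallel frame in the gauge of Step 2. Then $|dg|\lesssim|\chi\theta|+|a|+|b|$ tends to zero in $L^4$. By the Poincar\'e inequality, a subsequence of $g$ converges in mean square over the core to a constant $g_i\in SU(N)$. In the gauge of Step 2, (\ref{source}) therefore shows that
$$f_i/\delta\rightharpoonup\mu_i[p_i],\qquad\mu_i=(\lim\lambda_i^2/\delta)\Ad(g_i)\mu^{\sigma_i}.$$
Together with (\ref{equation}) and (\ref{quadratic}), this gives $(d\alpha)^\flat-2J\in L^2(M)$. By (\ref{Wphi}), the coclosed form $\beta=\alpha-\alpha_\mu$ has $(d\beta)^\flat\in L^2$. Hence $\beta\in H^1$, which proves (b).

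\emph{Step 5: the energy.} The connections $A$ and $\tilde A$ agree near $\partial B_i$, so the integrals of $\Tr F\wedge F$ and $\Tr\tilde F\wedge\tilde F$ over $B_i$ differ by a multiple of $8\pi^2$. By (U2), the difference is $8\pi^2\sigma_i$. Since $\Gamma+b$ is flat, we obtain
\begin{equation}\label{energy}
\begin{split}
e&=\int|F|_\psi^2+\int\psi\Tr\tilde F\wedge\tilde F\\
&=\int|F|_\psi^2-\int d\psi\wedge\Tr\left(a\wedge D_{\Gamma+b}a+\tfrac23a\wedge a\wedge a\right).
\end{split}
\end{equation}
The form $d\psi$ is supported away from $p$, so the last integral divided by $\delta^2$ tends to $\int d\psi\wedge\Tr(\alpha\wedge d\alpha)$. After passing to a subsequence $\Theta$ exists, and it is nonnegative by weak lower semicontinuity. Thus $e/\delta^2\to Q(\alpha)+\Theta$, and Lemma \ref{identities} gives the formula in (c). If $\mu$, $d\beta$ and $\Theta$ all vanished, then both $\lambda^2/\delta$ and $\delta^{-2}\int|F|^2_\psi$ would tend to zero, contrary to the definition of $\delta$.
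\end{proof}

\subsection{Coercivity and the gradient inequality}

\begin{prop}\label{inequalities}
For a positive configuration, there exists $\eps_0>0$ such that every $A\in\U_{\eps_0}$ satisfies the estimates of Proposition \ref{limit}(a), together with
\begin{align}
e&\asymp\delta^2,\label{coercive}\\
\delta&\lesssim\lambda^2+\tau,\label{slaved}\\
\delta^{3/2}&\lesssim\tau.\label{loj}
\end{align}
In particular $0<e^{3/4}\lesssim\tau$, and $\U_{\eps_0}$ contains no Yang-Mills connection.
\end{prop}

\begin{proof}
It suffices to show that each sequence $A_j\in\U_{\eps_j}$, with $\eps_j\to0$, has a subsequence along which these estimates hold with some constant. Take the subsequence of Proposition \ref{limit}. By (c) and positivity, $e/\delta^2$ has a finite positive limit, which gives (\ref{coercive}). The other two estimates are immediate along a subsequence with $\tau\ge c\delta$. We may therefore assume $\tau=o(\delta)$.

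On compact subsets of $M\setminus p$, the forms $F/\delta$ are bounded in $L^2$ by (a), and then in $H^1$ by (\ref{weitz}). So they converge strongly in $L^2_{loc}(M\setminus p)$. Near $p_i$, (\ref{weitz}) gives
\begin{equation}\label{L4}
\|F^{\sigma_i}\|_{L^4(B_{2\rho}(p_i))}\lesssim\delta+\tau.
\end{equation}
Hence $\int_{B_s(p_i)}|F|^2_\psi\lesssim s^2\delta^2$, and we conclude that $\Theta=0$.

Since $D^*F/\delta\to0$, we have $d^*d\alpha=0$ on $M\setminus p$, and so $d^*d\beta=0$ there. Forms vanishing near $p$ are dense in $H^1$, so $d\beta=0$. By (c), it follows that $\mu\ne0$. This means $\delta\lesssim\lambda^2$, which gives (\ref{slaved}).

It also follows that $F/\delta\to\Phi$ in $L^2_{loc}(M\setminus p)$. By (\ref{tracefree}), (\ref{L4}) and (a), for fixed $s>0$ and large $j$,
$$\int_{B_s(p_i)}|\LA S,\nabla^2h_x\RA|\lesssim s^{4/5}\|F^{\sigma_i}\|_{L^4(B_i)}\|r^2F\|_{20/11}\lesssim s^{4/5}\delta^2.$$
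Lemma \ref{identities} now shows that
$$P(h_x)/\delta^2\to-2W(\mu)<0.$$
On the other hand, (\ref{pohozaev}) and (a) give
$$|P(h_x)|\lesssim\tau\|rF\|\lesssim\tau\,\delta^{1/2}.$$
Comparing the two yields (\ref{loj}).
\end{proof}

\section{Bubbling at infinite time}

Every solution of the flow is smooth for all time \cite{lte}. We now show that a positive configuration attracts an open set of solutions.

\begin{thm}\label{main}
Fix a positive configuration. There exists $\eps_1>0$ such that every solution with $A(0)\in\U_{\eps_1}$ remains in $\U_{\eps_0}$ and has the following properties.

\noindent\emph{(a)} $\|F(t)\|^2>8\pi^2n$ for all $t$, and $\|F(t)\|^2-8\pi^2n\asymp t^{-2}$ as $t\to\infty$.

\noindent\emph{(b)} There are points $q_i\in\bar B_{\eps_0}(p_i)$ such that $|F(t)|^2dV\rightharpoonup8\pi^2\sum[q_i]$. Without any change of gauge, $A(t)$ converges in $L^2(M)$, and smoothly on compact subsets of $M\setminus\{q_1,\dots,q_n\}$, to a connection which is flat away from the $q_i$.

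\noindent\emph{(c)} Rescaled by $\lambda_i(t)$ about $x_i(t)$, the solution converges modulo gauge in $H^1_{loc}(\R^4)$ to $\theta^{\sigma_i}$. Moreover
$$\max_i\lambda_i(t)\asymp t^{-1/2},\qquad\|F(t)\|_\infty\ge ct.$$
The lower bounds for $\|F(t)\|^2-8\pi^2n$ and $\max\lambda_i$ have constants depending on the solution.
\end{thm}

\begin{proof}
\emph{Step 1: the solution remains in $\U_{\eps_0}$.} Let $[0,t_*)$ be the maximal interval on which it does. There $e'=-2\tau^2$ and $0<e^{3/4}\lesssim\tau$. Hence $(e^{1/4})'\le-c\tau$ and $e'\le-ce^{3/2}$, so that
\begin{equation}\label{length}
\int_t^{t_*}\tau\,ds\lesssim e(t)^{1/4},\qquad e(t)\lesssim t^{-2}.
\end{equation}
By (U1) and (U2), $e(0)\le(n+1)\eps_1$. For a fixed smooth function $h$, (\ref{pohozaev}) and (\ref{virial}) show that
\begin{equation}\label{variation}
\int_0^{t_*}\left|\frac d{dt}\int h|F|^2\right|dt\le C_h\left(e(0)+\int_0^{t_*}\tau\,dt\right)\le C_h\eps_1^{1/4}.
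\end{equation}

Choose $h$ to vanish on $\bigcup B_{\eps_0/2}(p_i)$ and to equal one outside $\bigcup B_{\eps_0}(p_i)$. Then the energy outside $\bigcup B_{\eps_0}(p_i)$ remains $O(\eps_1^{1/4})$. Taking $h=\zeta_i$ next, the energy of $B_i$ remains $8\pi^2+O(\eps_1^{1/4})$. By (\ref{coercive}), $\|F^{\sigma_i}\|^2_{L^2(B_i)}\lesssim\eps_1$. Finally $\|A(t)-A(0)\|\lesssim\eps_1^{1/4}$ by (\ref{length}). If $\eps_1$ is small, the inequalities defining $\U_{\eps_0}$ thus hold on $[0,t_*)$ with $\eps_0/2$ on their right-hand sides. Therefore $t_*=\infty$.

\emph{Step 2: convergence.} We now have $e>0$ and $\lambda^2\le\delta\lesssim1/t$. By (\ref{length}), $A(t)$ converges in $L^2$. By (\ref{variation}), the measures $|F|^2dV$ converge. Since $\|rF\|\to0$, the limit consists of one atom in each $B_i$, at the point $q_i=\lim x_i(t)$. Its mass is a multiple of $8\pi^2$ by Lemma \ref{compactness}, and so equals $8\pi^2$. Lemma \ref{profile} gives the convergence in (c). A ball of radius $\lambda_i$ has energy $4\pi^2$, so $\|F\|_\infty\ge c\lambda^{-2}\ge ct$.

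On compact sets which avoid the $q_i$, the energy tends to zero, and $\eps$-regularity bounds the curvature (\cite{waldron}, Lemma 3.1). Proposition 3.3 of \cite{waldron} then bounds the local $H^k$ norm of $A(s)-A(t)$, for $t\le s\le2t$, by a constant times $(t\,e(t-1))^{1/2}\lesssim t^{-1/2}$, provided that $A$ is locally bounded in $H^{k-1}$. Summing over dyadic intervals and inducting on $k$ gives smooth convergence, and proves (b).

\emph{Step 3: the lower bounds.} Define
$$m(t)=\min_y\int h_y|F(t)|^2,$$
where $y_i$ ranges over $\bar B_{\rho/2}(p_i)$. The ball $B_{\lambda_i/2}(y_i)$ has energy less than $4\pi^2$, while $B_i$ has energy at least $7\pi^2$. This gives the first of the inequalities
\begin{equation}\label{moment}
\lambda^2\lesssim m\lesssim\|rF\|^2\lesssim\lambda^2+\delta^2,
\end{equation}
and the choice $y=x$ gives the second. Since $B_{\lambda_i}(x_i)$ has energy $4\pi^2$, a minimizing $y$ satisfies $\dist(y_i,x_i)^2\lesssim m\lesssim\delta$. The estimate (\ref{L4}) holds throughout $\U_{\eps_0}$. Combining it with (\ref{tracefree}), for this $y$ we obtain
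$$|P(h_y)|\lesssim(\delta+\tau)\|r^2F\|_{4/3}+\delta\sum_i\|F^{\sigma_i}\|_{L^2(B_{2\rho}(p_i))}\|F\|\lesssim\delta^2+\tau^2.$$

The function $m$ is locally Lipschitz. Where it is differentiable, its derivative is given by (\ref{virial}) with $h=h_y$. By (\ref{slaved}) and (\ref{moment}), $\delta\lesssim m+\tau$. Hence there is a constant $K$ such that, for almost every $t$,
$$m'\ge-K(m^2+\tau^2).$$
Put $Y=m-Ke$. Then $m^2\le2Y^2+2K^2e^2$, and $e^2\lesssim\delta^4\lesssim\delta\tau^2$ by (\ref{loj}). Since $\delta\to0$, for large $t$ we have
$$Y'\ge K\tau^2-Km^2\ge-2KY^2.$$

Suppose that $Y>0$ at some such time. Then $m\ge Y\ge c/t$ from that time on. Since $\delta^2\lesssim t^{-2}$, (\ref{moment}) gives $\lambda^2\ge c/t$ for large $t$, and (\ref{coercive}) gives $e\ge ct^{-2}$. These are the required bounds.

It remains to exclude the case that $Y\le0$ for all large $t$. In that case $\lambda^2\lesssim e\lesssim\delta^2$, so (\ref{slaved}) gives $\delta\lesssim\tau$, and $e$ decays exponentially. Suppose $\sigma_1=+$, reversing orientation if necessary. The $\eps$-regularity estimate for $F^+$ (\cite{waldron}, Proposition 2.3, whose proof is local) bounds $\sup_{B_{\rho/2}(p_1)}|F^+(t)|$ by a constant times $\sup_{t-1\le s\le t}\|F^+(s)\|_{L^2(B_1)}$. This supremum is therefore integrable in time. Theorem 2.5 of \cite{waldron} states that, for small $s$ and $L\ge2$,
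$$\|F(t)\|^2_{L^2(B_{s/L}(q_1))}\le\|F(0)\|^2_{L^2(B_s(q_1))}+\frac{C}{\sqrt{\log L}}\int_0^t\|F^+\|_{L^\infty(B_s(q_1))}\,dt',$$
where $C$ depends on the total energy. For $s$ small and $L$ large, the right-hand side is less than $4\pi^2$ for all $t$. This contradicts (b).
\end{proof}

\section{Existence of stable configurations}

The kernels $\Pi(p_i,p_j)$ and $T(p_i,p_j)$ in (\ref{W}) depend continuously on the metric in the $C^\infty$ topology. Positivity is therefore an open condition on the metric, as long as (\ref{regular}) persists. It does persist in each of the examples below.

\begin{thm}\label{homogeneous}
Let $M=\R^4/\Z^4$ with $N=2$ or $3$, or let $M$ be the product of two unit spheres with $N\ge2$. On the trivial $SU(N)$-bundle there is a nonempty $H^1$-open set of initial connections for which
$$\|F^+(t)\|^2=\|F^-(t)\|^2>8\pi^2\quad\text{for all }t\ge0.$$
As $t\to\infty$, one instanton and one anti-instanton bubble off from a flat limit, as described in Theorem \ref{main}. The same holds for all sufficiently close metrics.
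\end{thm}

\begin{proof}
We exhibit a positive configuration with $\sigma_1=+$ and $\sigma_2=-$. The bundle then has $\kappa=0$, so it is trivial and $\|F^+\|^2=\|F^-\|^2=\frac12\|F\|^2$.

On the torus, take $p_1=0$ and $p_2=(\frac12,\frac12,\frac12,\frac12)$. For $N=2$, let $\Gamma$ have holonomy $\diag(\sqrt{-1},-\sqrt{-1})$ around each coordinate circle. For $N=3$, let it have holonomy $\diag(1,-1,-1)$ around the first circle and $\diag(-1,-1,1)$ around the other three. The adjoint bundle is the sum of the trivial bundle of diagonal matrices $\mathfrak t$ and of flat real line bundles, each of which has holonomy $-1$ around exactly one, three or four of the circles. These line bundles have no cohomology. So for any metric the harmonic forms take values in $\mathfrak t$, and (\ref{regular}) holds.

On each line bundle summand, the kernel $T(x,0)$ is a linear function of the Hessian of the scalar Green's function $G_0(x)$. It depends only on the trace-free part, because $\sum_a(2\,dx^a\wedge\iota_{\partial_a}-1)=0$ on two-forms. The function $G_0$ is even in each variable. Under $x_a\mapsto1-x_a$ it is therefore odd if the holonomy around the $a$th circle is $-1$, and even otherwise. If it is odd in one, three or four variables, all its second derivatives vanish at $p_2$. If it is odd in none, its Hessian at $p_2$ is diagonal, and is a multiple of the identity by permutation symmetry. Thus $T(p_2,p_1)=0$, and
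$$W(\mu)=2|\mathrm{pr}_{\mathfrak t}\,\mu_1|^2+2|\mathrm{pr}_{\mathfrak t}\,\mu_2|^2.$$

The image of a nonzero $\mu_i$ is $\su(V)$ for a plane $V\subset\mathbb C^N$. Choose a standard basis vector whose orthogonal projection $v$ onto $V$ is nonzero. The element $\sqrt{-1}\,(vv^*-\frac12|v|^2\,\mathrm{pr}_V)$ of $\su(V)$ has $\frac{\sqrt{-1}}2|v|^4$ as the corresponding diagonal entry. So $\mathrm{pr}_{\mathfrak t}\,\mu_i\ne0$, and the configuration is positive.

On $S^2\times S^2$, let $\Gamma$ be the product connection, let $p_1$ be the pair of north poles, and let $p_2$ be the pair of south poles. Write $\omega^\pm$ for the sum and difference of the two area forms. The map $T(p_2,p_1):\Lambda^+_{p_1}\to\Lambda^-_{p_2}$ commutes with the torus of rotations fixing both points. The nonzero weights of this torus are $\pm(1,1)$ on $\Lambda^+$ and $\pm(1,-1)$ on $\Lambda^-$. Hence the only possible component sends $\omega^+$ to a multiple of $\omega^-$. Exchanging the factors fixes both points, preserves $\omega^+$ and negates $\omega^-$, so this component vanishes too. Therefore
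$$W(\mu)=2\sum_{i=1}^2|\mu_i(\omega^{\sigma_i})|^2/\|\omega^{\sigma_i}\|^2.$$
This is positive, because a nonzero $\mu_i$ is injective as a map $\Lambda^{\sigma_i}\to\su(N)$.
\end{proof}

Call a configuration \emph{attracting} if, for some $\eps>0$, every solution starting in $\U_\eps$ has $\lim\|F(t)\|^2=8\pi^2n$. Theorem \ref{main} says that positive configurations are attracting. The following converse is in the spirit of the energy-lowering constructions of \cite{taubespath}.

\begin{prop}\label{converse}
If $W(\mu)<0$ for some $\mu\in\Cone$, then each $\U_\eps$ contains a connection with $e<0$. In particular, the configuration is not attracting.
\end{prop}

\begin{proof}
We may assume that every $\mu_i$ is nonzero. For each $i$, choose a metric on $S^4$ which contains an isometric copy of $B_{3\rho}(p_i)$. Since $H^2(S^4)=0$, Taubes's theorem \cite{taubes} provides connections $I_{i,s}$ of energy $8\pi^2$ with $F^{\sigma_i}=0$, which concentrate at $p_i$ as $s\to0$ with $\lambda_i^2/s\to|\mu_i|/|\mu^{\sigma_i}|$.

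Apply Proposition \ref{limit} on $S^4$, with the product connection and $\psi\equiv\sigma_i$. Along a sequence $s\to0$ we obtain connection forms $a_{i,s}$ for $I_{i,s}$ outside the core, with $a_{i,s}/s\to\alpha_i$. The convergence is smooth away from $p_i$, by ellipticity. After a constant gauge transformation, Step 4 of that proof gives $(d\alpha_i)^{\sigma_i}=\mu_i[p_i]$ and $d^*\alpha_i=0$. Using $\Gamma$-parallel frames near the $p_i$, it follows that
$$\beta=\alpha_\mu-\sum\zeta_i\alpha_i\in H^1(M).$$

Let $v$ be a smooth one-form vanishing near $p$. Define $A_s$ to be $I_{i,s}$ on the cores and $\Gamma+\sum\zeta_ia_{i,s}+sv$ elsewhere. Then $A_s\in\U_\eps$ for small $s$, and $F^{\sigma_i}_{A_s}=0$ on a fixed neighborhood of $p_i$. By (\ref{energy}) and Lemma \ref{identities},
$$e(A_s)/s^2\to Q(\alpha_\mu-\beta+v)=W(\mu)+\|d(v-\beta)\|^2.$$
This is negative if $v$ is close to $\beta$ in $H^1$.
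\end{proof}

\begin{thm}\label{topological}
Suppose that $b_1(M)\le1$ and $N\ge2$, and let $\Gamma$ be the product connection.

\noindent\emph{(a)} Let $0\le k\le b^+$ and $0\le l\le b^-$, with $k+l\ge1$. For a nonempty open set of metrics on $M$, there is a positive configuration of $k$ instantons and $l$ anti-instantons. For these metrics, on the bundle with $\kappa=k-l$, an open set of solutions bubbles as in Theorem \ref{main} and satisfies
$$\|F^-(t)\|^2>8\pi^2k,\qquad\|F^+(t)\|^2>8\pi^2l\qquad\text{for all }t\ge0.$$

\noindent\emph{(b)} If $b^+=0$ or $b^-=0$, then no configuration in which both signs occur is attracting, for any metric.
\end{thm}

\begin{proof}
(a) Choose $n=k+l$ pairwise orthogonal integral homology classes, $k$ with positive square and $l$ with negative square. Represent them by connected embedded surfaces $\Sigma_i$, and make these disjoint by adding tubes. Let $\sigma_i$ be the sign of $\Sigma_i\cdot\Sigma_i$, and let $V_i$ be disjoint tubular neighborhoods. Take a metric which is a product near each $\partial V_i$, and insert cylinders of length $L$ along these hypersurfaces. Let $\hat V_i$ denote $V_i$ with an infinite cylinder attached. Since $\Gamma$ is trivial, it suffices to study $\Pi$ and $T$ on real forms.

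By \cite{aps}, Proposition 4.9 and Corollary 4.11, the $L^2$ harmonic two-forms on $\hat V_i$ map isomorphically onto the image of $H^2(V_i,\partial V_i)$ in $H^2(V_i)$, and their splitting into types computes the signature. They are therefore spanned by a single form $\eta_i$, of type $\sigma_i$, with nonzero period on $\Sigma_i$. Choose an interior point $p_i\in V_i$ at which $\eta_i\ne0$.

Let $i\ne j$, and let $\omega$ be a smooth two-form supported in $V_j$. The exact part $dd^*G\omega$ is bounded in $L^2$ independently of $L$, and is closed and coclosed away from $V_j$. Any limit of it on $\hat V_i$ as $L\to\infty$ is an $L^2$ harmonic form with zero period, and so vanishes. Applying this to $*\omega$ shows that the coexact part of $\omega$ also tends to zero on $V_i$. Hence so do $\Pi\omega$ and $T\omega$. The kernels of $\Pi$ and $T$ on $V_i\times V_j$ are harmonic in each variable and define operators of norm at most one, so they are locally bounded in $C^1$. It follows that
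$$\Pi(p_i,p_j)\to0,\qquad T(p_i,p_j)\to0\qquad(L\to\infty).$$

Now let $\phi_i$ be a Thom form for $\Sigma_i$ supported in $V_i$. The harmonic form $\Pi\phi_i$ has norm at most $\|\phi_i\|$, and has period $\Sigma_i\cdot\Sigma_i$ on $\Sigma_i$. On $\hat V_i$ it therefore converges to a nonzero multiple of $\eta_i$. Since a nonzero $\mu_i\in\Cone^{\sigma_i}$ is a multiple of an isometric embedding, for large $L$ we have
$$\LA\mu_i,\Pi(p_i,p_i)\mu_i\RA\ge\frac{|\LA\mu_i,\Pi\phi_i(p_i)\RA|^2}{\|\phi_i\|^2}\ge c|\mu_i|^2,$$
with $c$ independent of $L$. So the configuration is positive for large $L$. The bounds on $\|F^\pm\|$ follow from Theorem \ref{main}(a) and the Chern-Weil formula.

(b) By symmetry, assume $b^-=0$, $\sigma_1=+$ and $\sigma_2=-$. For $\mu=(\mu_1,\mu_2,0,\dots,0)$,
$$W(\mu)=2\LA\mu_1,\Pi(p_1,p_1)\mu_1\RA-4\LA\mu_1,T(p_1,p_2)\mu_2\RA.$$
The kernel $T(p_1,\cdot):\Lambda^-\to\Lambda^+_{p_1}$ is harmonic and has a pole at $p_1$. By unique continuation, it is nonzero after an arbitrarily small displacement of $p_2$. Each cone $\Cone^\sigma$ spans $\Lambda^\sigma\otimes\su(N)$, which is irreducible under $SO(4)\times SU(N)$. So the last pairing is not identically zero on $\Cone$. Its average over $\Ad(SU(N))\mu_2$ is zero, so it takes a positive value. Multiplying $\mu_2$ by a large number then makes $W$ negative. If the displacement is small, the connections constructed in Proposition \ref{converse} lie in the set $\U_\eps$ of the original configuration. That configuration is therefore not attracting.
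\end{proof}

\end{document}
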